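\documentclass[leqno]{amsart}
\usepackage{amssymb}

\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\fg}{{\mathfrak{g}}}
\newcommand{\fc}{{\mathfrak{c}}}
\newcommand{\half}{{\tfrac12}}

\newcommand\Irr{\operatorname{Irr}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Cent{\operatorname{C}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}


\title{On the integral span of generalized Gelfand--Graev characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over $\F_q$. Kawanaka conjectured
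that the generalized Gelfand--Graev characters are a $\Z$-basis for the
virtual characters of $G(\F_q)$ which vanish outside the unipotent elements.
Geck and H\'ezard proved this for groups with connected center in large
characteristic, by means of character sheaves and a case-by-case analysis.
We give a short uniform proof, based on Brauer's induction theorem, Clifford
theory and standard facts about nilpotent orbits. It requires no hypothesis
on $q$ or on the center, and it applies in good characteristic.
\end{abstract}

\maketitle

\pagestyle{myheadings}
\markboth{Generalized Gelfand--Graev characters}{Generalized Gelfand--Graev
characters}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction} \label{sec1}

Let $q$ be a power of a prime $p$, and let $G$ be a connected reductive group
over $\overline{\F}_p$ with an $\F_q$-structure, given by a Frobenius map $F$.
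When $p$ is good for $G$, Kawanaka \cite{K1}, \cite{K2} attaches to each
unipotent class of the finite group $G^F$ a {\em generalized Gelfand--Graev
representation} (GGGR). These representations are induced from $p$-subgroups,
so their characters are unipotently supported. Kawanaka conjectured that
every unipotently supported virtual character is an integral combination of
them, in a unique way.

For groups with connected center, he settled type $A$ and the exceptional
types \cite[Theorem~2.4.3]{K3}. Geck and H\'ezard \cite[Theorem~4.5]{GH} then
proved the conjecture for all groups with connected center, provided that
$p$ and $q$ are large. Under the same proviso, Taylor \cite{T1} extended
their method to simple groups other than the spin and half-spin groups. That
method finds irreducible characters whose scalar products with the GGGR's
form a unimodular matrix. It draws on Lusztig's classification of the
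irreducible characters, on his theory of unipotent supports \cite{Lu}, on
Shoji's comparison of character sheaves with almost characters \cite{Sh}, and
on the case-by-case verifications in \cite{He}.

In this paper we reprove the theorem of Geck and H\'ezard without any of
these results. In particular, we neither use nor reprove their statements
on the restriction of character sheaves. By Brauer's theorem, it is enough to
expand a character induced from a $p$-subgroup in terms of GGGR's. To do
this, we consider the unipotent radical defined by a cocharacter $\lambda$,
and those of its characters which lie over the linear character defined by a
nilpotent element $x$ of $\lambda$-weight $-1$; see Section~2. In Section~3
we let $\lambda$ move along a ray. Whenever the groups change, Clifford theory
transports our characters, up to terms belonging to larger nilpotent orbits.
Far out on the ray only one irreducible character is left, and a dimension
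count shows that it induces to the GGGR of $x$, again up to such terms. The
conjecture follows in Section~4, for all $q$ and with no condition on the
center; see Theorem~\ref{main} and Remark~\ref{good}.

The technique has its origin in the theory of groups over local and global
fields. Our subgroups and linear characters are modelled on the $K$-types of
Moy and Prasad \cite{MP}. The ray is the one used by Gomez, Gourevitch and
Sahi \cite{GGS} to compare degenerate Whittaker models; a finite version of
their comparison appears, for special orthogonal groups, in \cite{LW}.
Moving a filtration and inducting on the size of a nilpotent orbit is the
``descent and recovery'' method of Waldspurger and DeBacker (see \cite{DB}),
and it also underlies the reduction principle for Fourier coefficients in
\cite{GGKPS}. What we add is a form of this argument which applies to
arbitrary characters of $p$-subgroups and keeps all coefficients integral.

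%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Gradings, nilpotent elements and linear characters} \label{sec2}

Until Remark~\ref{good}, we assume that $p$ is {\em very good} for $G$: it is
good, and it does not divide $n+1$ for any component of type $A_n$. Every
large prime has this property. The Lie algebra $\fg$ of $G$ then has a
non-degenerate $G$-invariant symmetric bilinear form $\kappa$, which we take
to be defined over $\F_q$; see \cite[I.5]{SS}. The adjoint action is written
$g\cdot x$, and $\cO_x=G\cdot x$. We fix a non-trivial additive character
$\psi\colon \F_q\rightarrow\C^\times$.

By a {\em cocharacter} we always mean a rational cocharacter defined over
$\F_q$, that is, a homomorphism $\overline{\F}_p^\times\rightarrow G$ defined
over $\F_q$, formally divided by a positive integer. Commuting cocharacters
$\lambda,\nu$ lie in a common $F$-stable maximal torus $T$, so we can form
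their rational linear combinations. Symbols such as $\fg(\lambda=r)$ or
$\fg(\lambda=0,\nu>0)$ denote the sum of the weight spaces of $T$ whose
weights satisfy the stated conditions. For conditions which are closed under
addition, $G(\lambda\geq 1)$, $G(\lambda=0,\nu>0)$, \ldots\ denote the
corresponding connected $F$-stable subgroups. They are generated by root
subgroups, together with $T$ if the zero weight is allowed. We set
\[ P_\lambda=G(\lambda\geq 0)^F,\quad U_\lambda=G(\lambda>0)^F,\quad
K_\lambda=G(\lambda\geq 1)^F,\quad K_\lambda^+=G(\lambda>1)^F.\]
The last three groups are normal $p$-subgroups of $P_\lambda$.

Let $u_\alpha$ parametrize the root subgroup of $\alpha$, and let
$e_\alpha=du_\alpha(1)$. By Chevalley's commutator relations, for $r>0$ there
is an isomorphism
\begin{equation} \label{graded}
G(\lambda\geq r)/G(\lambda>r)\stackrel{\sim}{\longrightarrow}\fg(\lambda=r),
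\qquad \prod_\alpha u_\alpha(c_\alpha)\mapsto
\sum_{\langle\alpha,\lambda\rangle=r}c_\alpha e_\alpha .
\end{equation}
These isomorphisms commute with $F$ and with the action of $G(\lambda=0)$,
and they turn commutators into Lie brackets. By Lang's theorem, they induce
isomorphisms between the corresponding quotients of $F$-fixed points and the
spaces $\fg(\lambda=r)^F$.

We call $(\lambda,x)$ a {\em pair} if $x\in\fg(\lambda=-1)^F$; then $x$ is
nilpotent. A pair defines a linear character of $K_\lambda$ by
\[ \psi_x\Bigl(\prod_\alpha u_\alpha(c_\alpha)\Bigr)=
\psi\Bigl(\kappa\bigl(x,\sum_\alpha c_\alpha e_\alpha\bigr)\Bigr).\]
This formula does not involve $\lambda$, so we use the same symbol $\psi_x$
for commuting cocharacters. By (\ref{graded}), the map $x\mapsto\psi_x$ is a
$G(\lambda=0)^F$-equivariant bijection from $\fg(\lambda=-1)^F$ onto
$\Irr(K_\lambda/K_\lambda^+)$. Each $\psi_x$ is invariant under $U_\lambda$.
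We write
\[ R(\lambda,x)=\mbox{the $\Z$-span of the irreducible characters of
$U_\lambda$ lying over $\psi_x$}.\]

A cocharacter $\delta$ is called {\em neutral} for a nilpotent element $x$
if $-2\delta$ is associated with $x$ in the sense of \cite[5.3]{Ja}. For large
$p$, this is the grading given by an $\mathfrak{sl}_2$-triple, scaled so that
$x$ has weight $-1$. The following standard facts are all that we need about
nilpotent orbits.

\begin{prop}[See \cite{SS}, \cite{Ja}, \cite{Mc}] \label{facts}
Let $x\in\fg^F$ be nilpotent.
\begin{itemize}
\item[(a)] The tangent space of $\cO_x$ at $x$ is $[\fg,x]$.
\item[(b)] There is a neutral cocharacter $\delta$ for $x$. If $(\lambda,x)$
is a pair, then $\delta$ can be chosen to commute with $\lambda$.
\item[(c)] The weights of $\delta$ on $\fg$ lie in $\half\Z$, and
$x\in\fg(\delta=-1)$. The centralizers of $x$ satisfy $\Cent_G(x)\subseteq
G(\delta\leq 0)$ and $\fc_\fg(x)\subseteq\fg(\delta\leq 0)$.
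\item[(d)] The group $C=\Cent_G(x)\cap G(\delta=0)$ is reductive, and all its
unipotent elements lie in $C^\circ$.
\end{itemize}
\end{prop}

\begin{proof} Part (a) is the separability of orbits; see \cite[I.5.2,
I.5.6]{SS}. For (b), we may assume $x\neq 0$. The stabilizer of the line
through $x$ has an $F$-stable maximal torus, and we can choose one containing
the image of $\lambda$. This torus has a unique cocharacter associated with
$x$ \cite[Lemma~25]{Mc}, and uniqueness shows that it is defined over $\F_q$.
For (c), and for the fact that $C$ is a Levi factor of $\Cent_G(x)$, see
\cite[5.9--5.11]{Ja}; the inclusion for $\fc_\fg(x)$ follows from that for
$\Cent_G(x)$ by separability. Finally, the unipotent elements of $\Cent_G(x)$
lie in $\Cent_G(x)^\circ$, by \cite[Prop.~12]{MS} and Springer's isomorphism.
\end{proof}

Since $[\fg,x]$ is the orthogonal of $\fc_\fg(x)$, part (c) gives
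\begin{equation} \label{onto}
\fg(\delta<0)\subseteq[\fg,x].
\end{equation}
It also shows that the alternating form $\omega(a,b)=\kappa(x,[a,b])$ on
$\fg(\delta=\half)$ is non-degenerate. Now $U_\delta/K_\delta\cong
\fg(\delta=\half)^F$, and the pairing on this group obtained by evaluating
$\psi_x$ on commutators is $\psi\circ\omega$. Hence, as for a Heisenberg
group, $U_\delta$ has just one irreducible character $\xi$ over $\psi_x$, and
\begin{equation} \label{heis}
\Ind_{K_\delta}^{U_\delta}(\psi_x)=q^{n/2}\,\xi,\qquad\mbox{where }
n=\dim\fg(\delta=\half).
\end{equation}
The character of the GGGR attached to $x$ is, by definition,
\[ \gamma_x=\Ind_{U_\delta}^{G^F}(\xi).\]
It depends only on the $G^F$-orbit of $x$; see \cite{K2}, \cite[\S 2]{Lu},
\cite[\S 5]{T2}. In these references the GGGR's are labelled by the unipotent
classes of $G^F$. The two labellings correspond under a bijection between
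these classes and the nilpotent $G^F$-orbits in $\fg^F$, which comes from
Springer's isomorphism.

Next we describe the effect of a small change of the cocharacter. Let
$(\lambda,x)$ be a pair, and let $\nu$ be a cocharacter which commutes with
$\lambda$ and fixes $x$. Put $\lambda'=\lambda+\varepsilon\nu$, where
$\varepsilon>0$ is rational and small, and let
\[ N=G(\lambda=0,\nu>0)^F,\qquad Y=x+\fg(\lambda=-1,\nu>0)^F.\]
Then $(\lambda',x)$ is a pair, $N$ acts on $Y$, and
\begin{equation} \label{perturb}
U_{\lambda'}=N U_\lambda,\qquad K_\lambda^+\subseteq K_{\lambda'}\subseteq
K_\lambda,\qquad \Ind_{K_{\lambda'}}^{K_\lambda}(\psi_x)=\sum_{y\in Y}\psi_y.
\end{equation}
The last formula holds because the image of $K_{\lambda'}$ in
$\fg(\lambda=1)^F$ is $\fg(\lambda=1,\nu\geq 0)^F$, whose annihilator in
$\fg(\lambda=-1)^F$ is $\fg(\lambda=-1,\nu>0)^F$. The orbits of $N$ on $Y$
are controlled by a variant of the usual transverse slice argument.

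\begin{lem} \label{slice} If $y\in Y$, then $y\in N\cdot x$ or
$\dim\cO_y>\dim\cO_x$. If $\fg(\lambda=-1,\nu>0)\subseteq[\fg,x]$, then
$Y=N\cdot x$.
\end{lem}

\begin{proof} We may assume that $\nu$ is integral. If $y\neq x$, let $z$ be
the non-zero component of $y-x$ of lowest $\nu$-weight, say $m>0$. Suppose
that $z\in[\fg,x]$. As $\operatorname{ad}x$ is homogeneous and defined over
$\F_q$, we have $z=[x,a]$ for some $a\in\fg(\lambda=0,\nu=m)^F$. By
(\ref{graded}), applied to the group $G(\lambda=0)$ and to $\nu$, we can lift
$a$ to an element $g\in G(\lambda=0,\nu\geq m)^F\subseteq N$. Then
\[ g\cdot y\equiv y+[a,x]\equiv x \pmod{\fg(\nu>m)}.\]
After finitely many such replacements of $y$, we have either $y=x$ or
$z\notin[\fg,x]$. This already proves the second assertion.

Assume that $z\notin[\fg,x]$. The curve $c\mapsto\nu(c)\cdot y=x+c^mz+\cdots$
shows that $x$ lies in the closure of $\cO_y$. If we had $y\in\cO_x$, then
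every polynomial vanishing on $\cO_x$ would vanish on this curve, so its
differential at $x$ would annihilate $z$. Thus $z$ would be tangent to
$\cO_x$, contrary to Proposition~\ref{facts}(a). Hence $\cO_x$ lies in the
boundary of $\cO_y$, and so it has smaller dimension.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Moving the grading} \label{sec3}

If $\chi$ is a virtual character of a subgroup of $G^F$, we write $\chi^G$
for the induced virtual character of $G^F$. For $d\geq 0$, let $\cM_d$ be the
$\Z$-module spanned by all
\[ \chi^G,\qquad\mbox{where $(\lambda,x)$ is a pair, $\dim\cO_x\geq d$ and
$\chi\in R(\lambda,x)$}.\]
Thus $\cM_0\supseteq\cM_1\supseteq\cdots$, and $\cM_d=0$ for $d>\dim G$. We
first check that nothing is gained by allowing other $p$-subgroups in place
of $U_\lambda$.

\begin{lem} \label{psub} Let $(\lambda,x)$ be a pair and $d=\dim\cO_x$. Let
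$Q$ be a $p$-group with $K_\lambda\subseteq Q\subseteq P_\lambda$, and let
$\chi\in\Irr(Q)$ restrict to a multiple of $\psi_x$ on $K_\lambda$. Then
$\chi^G\in\cM_d$.
\end{lem}

\begin{proof} Choose a neutral $\delta$ for $x$ which commutes with
$\lambda$, and let $C$ be as in Proposition~\ref{facts}(d). Then
$\mu=\lambda-\delta$ is a cocharacter of $C$. Since $\psi_x$ is
$Q$-invariant, the projection of $Q$ to the Levi factor $G(\lambda=0)$
fixes~$x$. By Proposition~\ref{facts}(c), it therefore lies in
\[ G(\lambda=0,\delta\leq 0)=G(\lambda=0,\mu\geq 0).\]
Project further to $G(\lambda=0,\mu=0)$. This second projection is a limit of
conjugations by $\mu$, so its image $Q_1$ still fixes $x$. Thus $Q_1$ is a
$p$-subgroup of $C^F$ which centralizes $\mu$.

By Proposition~\ref{facts}(d), $Q_1$ lies in the centralizer $D$ of $\mu$ in
$C^\circ$, a connected reductive group. Hence it lies in the unipotent
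radical of an $F$-stable Borel subgroup of $D$, and so $Q_1\subseteq
G(\eta>0)$ for some cocharacter $\eta$ of $D$. For small $\varepsilon>0$, put
$\lambda'=\lambda+\varepsilon\mu+\varepsilon^2\eta$. Then $(\lambda',x)$ is a
pair, and
\[ K_{\lambda'}\subseteq K_\lambda\subseteq Q\subseteq U_{\lambda'}.\]
As $K_{\lambda'}$ is normal in $U_{\lambda'}$ and its character $\psi_x$ is
invariant, we have $\Ind_Q^{U_{\lambda'}}(\chi)\in R(\lambda',x)$. The lemma
follows by transitivity of induction.
\end{proof}

We come to the main step of the argument.

\begin{prop} \label{ray} Let $(\lambda,x)$ be a pair and $d=\dim\cO_x$. Then
\[ \chi^G\in\Z\gamma_x+\cM_{d+1}\qquad\mbox{for all $\chi\in R(\lambda,x)$}.\]
\end{prop}

\begin{proof} Again choose a neutral $\delta$ commuting with $\lambda$, and
let $\mu=\lambda-\delta$. For rational $t\geq 0$, put
$\lambda_t=\delta+t\mu$. Each $(\lambda_t,x)$ is a pair, and we have
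$\lambda_0=\delta$ and $\lambda_1=\lambda$. Write $U_t$, $K_t$, $R_t$ for
$U_{\lambda_t}$, $K_{\lambda_t}$, $R(\lambda_t,x)$, and set
\[ \rho_t=\Ind_{K_t}^{U_t}(\psi_x)\in R_t,\qquad
c(t)=\dim\fg(0<\lambda_t<1,\ \mu<0).\]
We claim that, whenever $0\leq s\leq t$, there is a $\Z$-linear map
$J\colon R_s\rightarrow R_t$ such that
\begin{equation} \label{claim}
J(\chi)^G\equiv\chi^G \bmod \cM_{d+1}\quad(\chi\in R_s)\qquad\mbox{and}\qquad
J(\rho_s)=q^{c(s)-c(t)}\rho_t.
\end{equation}
These properties are preserved under composition. Moreover, $U_t$, $K_t$ and
$c(t)$ change at only finitely many rational values of $t$. So it suffices to
consider a small step away from a given value, and a small step towards one.

\smallskip
{\em Case 1: $s$ is given and $t=s+\varepsilon$.} We use (\ref{perturb}) with
$(\lambda_s,\mu)$ in the role of $(\lambda,\nu)$. Then $K_t\subseteq K_s
\subseteq U_s\subseteq U_t$, and we let $J=\Ind_{U_s}^{U_t}$. This maps $R_s$
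into $R_t$, because $\psi_x\in\Irr(K_t)$ is $U_t$-invariant, and clearly
$J(\chi)^G=\chi^G$. By (\ref{onto}), we have
\[ \fg(\lambda_s=-1,\mu>0)\subseteq\fg(\delta<0)\subseteq[\fg,x].\]
So Lemma~\ref{slice} shows that all $\psi_y$ with $y\in Y$ are conjugate
under $N\subseteq U_t$, whence
\[ \rho_t=\sum_{y\in Y}\Ind_{K_s}^{U_t}(\psi_y)=|Y|\,J(\rho_s).\]
Since $\log_q|Y|=\dim\fg(\lambda_s=1,\mu<0)=c(t)-c(s)$, this proves
(\ref{claim}).

\smallskip
{\em Case 2: $t>0$ is given and $s=t-\varepsilon$.} We use (\ref{perturb})
with $(\lambda_t,-\mu)$ in the role of $(\lambda,\nu)$. Now $U_s=NU_t$, where
\[ N=G(\lambda_t=0,\mu<0)^F\subseteq G(\delta>0).\]
By Proposition~\ref{facts}(c), no non-trivial element of $N$ fixes $x$. Hence
$|N\cdot x|=|N|$, and the stabilizer of $\psi_x\in\Irr(K_t)$ in $U_s$
is~$U_t$.

Let $\chi\in R_s$ be irreducible. By (\ref{perturb}), it lies over
$\psi_y\in\Irr(K_t)$ for some $y\in Y$, which is unique up to the action of
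$N$. By Clifford's theorem, $\chi$ is induced from a unique irreducible
character $\chi'$, lying over $\psi_y$, of the stabilizer of $\psi_y$
in~$U_s$. If $y\in N\cdot x$, we take $y=x$; then $\chi'\in R_t$, and we set
$J(\chi)=\chi'$. Otherwise $\dim\cO_y>d$ by Lemma~\ref{slice}. Then
$\chi^G=(\chi')^G\in\cM_{d+1}$ by Lemma~\ref{psub}, applied to the pair
$(\lambda_t,y)$, and we set $J(\chi)=0$. This defines $J$ and proves the
congruence in (\ref{claim}). Next, consider the sum
\[ \rho_s=\sum_{y\in Y}\Ind_{K_t}^{U_s}(\psi_y).\]
Each term with $y\in N\cdot x$ equals $\Ind_{U_t}^{U_s}(\rho_t)$, which $J$
sends to $\rho_t$. The other terms are sent to $0$. So $J(\rho_s)=|N|\rho_t$.
Since $\log_q|N|=\dim\fg(\lambda_t=0,\mu<0)=c(s)-c(t)$, the claim is proved.

\smallskip
Now let $t\geq 1$ be very large. Then $c(t)=0$, and with $V=G(\mu>0)^F$ we
have
\[ U_t=G(\mu=0,\delta>0)^F\,V,\qquad K_t=G(\mu=0,\delta\geq 1)^F\,V.\]
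The character $\psi_x$ is trivial on $V$. The form $\omega$ is
$\mu$-invariant, so it is non-degenerate on $\fg(\delta=\half,\mu=0)$, and it
puts $\fg(\delta=\half,\mu<0)$ in duality with $\fg(\delta=\half,\mu>0)$.
Let $m=\dim\fg(\delta=\half,\mu=0)$. The first fact shows, exactly as in
(\ref{heis}), that
\[ R_t=\Z\xi_\infty\qquad\mbox{and}\qquad\rho_t=q^{m/2}\xi_\infty\]
for a single irreducible character $\xi_\infty$. The second shows that
$n=m+2c(0)$. So, by (\ref{heis}) and (\ref{claim}), the map
$J\colon R_0\rightarrow R_t$ satisfies
\[ J(\xi)=q^{-n/2}J(\rho_0)=q^{-n/2+c(0)+m/2}\,\xi_\infty=\xi_\infty.\]
Therefore $\gamma_x=\xi^G\equiv\xi_\infty^G \bmod \cM_{d+1}$. On the other
hand, the map $J\colon R_1\rightarrow R_t$ shows that, for any
$\chi\in R_1=R(\lambda,x)$, the virtual character $\chi^G$ is congruent to an
integer multiple of $\xi_\infty^G$. This completes the proof.
\end{proof}

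%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Kawanaka's conjecture} \label{sec4}

Let $X$ be the $\Z$-module of all virtual characters of $G^F$ which vanish
outside the unipotent elements. Let $x_1,\ldots,x_r$ represent the nilpotent
$G^F$-orbits in $\fg^F$. As recalled in Section~2, $r$ is the number of
unipotent classes of $G^F$, and $\gamma_{x_1},\ldots,\gamma_{x_r}$ are the
characters of the GGGR's attached to these classes.

\begin{conj}[Kawanaka \protect{\cite[(3.3.1)]{K1}}] \label{Kconj}
The characters $\gamma_{x_1},\ldots,\gamma_{x_r}$ are a $\Z$-basis of $X$.
\end{conj}

The unipotent elements of $G^F$ are precisely its $p$-elements. We can
therefore apply the following well-known consequence of Brauer's induction
theorem, whose proof we include.

\begin{lem} \label{brauer} Let $H$ be a finite group, and let $\chi$ be a
virtual character of $H$ which vanishes outside the $p$-elements. Then $\chi$
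is an integral combination of characters induced from $p$-subgroups.
\end{lem}

\begin{proof} By Brauer's theorem, $1_H=\sum_i\Ind_{E_i}^H(\theta_i)$, where
the $E_i$ are nilpotent subgroups and the $\theta_i$ are virtual characters.
Then $\chi=\sum_i\Ind_{E_i}^H(\theta_i\cdot\chi|_{E_i})$. So we may assume
that $H=Q\times A$, where $Q$ is a $p$-group and $p\nmid|A|$. Write
$\chi=\sum_{\alpha\in\Irr(A)}\chi_\alpha\times\alpha$, with virtual
characters $\chi_\alpha$ of $Q$. Since $\chi$ vanishes outside $Q$, we have
$\chi_\alpha=\alpha(1)|A|^{-1}\chi|_Q=\alpha(1)\chi_1$, where $\chi_1$
belongs to the trivial character of $A$. Hence $\chi=\Ind_Q^H(\chi_1)$.
\end{proof}

\begin{thm} \label{main} Let $G$ be a connected reductive group over $\F_q$,
and assume that $p$ is very good for $G$. Then Conjecture~\ref{Kconj} holds.
\end{thm}

\begin{proof} For the pair $(\lambda,x)=(0,0)$, we have $K_\lambda=\{1\}$ and
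$P_\lambda=G^F$. So Lemma~\ref{psub} shows that $\cM_0$ contains every
character induced from a $p$-subgroup, and Lemma~\ref{brauer} gives
$X\subseteq\cM_0$. By Proposition~\ref{ray}, we have
\[ \cM_d\subseteq\Z\gamma_{x_1}+\cdots+\Z\gamma_{x_r}+\cM_{d+1}\qquad
\mbox{for all $d\geq 0$}.\]
As $\cM_d=0$ for large $d$, it follows that the elements $\gamma_{x_i}\in X$
generate $X$.

The characters induced from $p$-subgroups span the complex vector space of
all unipotently supported class functions on $G^F$. Hence so do
$\gamma_{x_1},\ldots,\gamma_{x_r}$. This space has dimension $r$, so they are
linearly independent.
\end{proof}

This contains \cite[Theorem~4.5]{GH}, where $p$ and $q$ are large and the
center of $G$ is connected.

\begin{rem} \label{good} The same proof works if $p$ is only assumed to be
good, after a change in the meaning of $\fg$. Let $\tilde{G}$ be obtained
from the simply connected cover of the derived group of $G$ by replacing each
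factor $\operatorname{SL}_n$ by $\operatorname{GL}_n$. The map $F$ extends to
$\tilde{G}$. Let $\fg$ be the Lie algebra of $\tilde{G}$, on which $G$ acts
through the common adjoint group. This identifies the root subgroups and the
root spaces of $G$ with those of $\tilde{G}$, and the rational cocharacters
of the two groups correspond up to central ones.

The group $\tilde{G}$ satisfies the standard hypotheses of \cite[2.9]{Ja}, so
the form $\kappa$ exists and the orbits of $\tilde{G}$ on $\fg$ are
separable. This gives Proposition~\ref{facts}(a) and the inclusion for
$\fc_\fg(x)$ in (c). The results quoted for the rest of that proposition hold
in any good characteristic. The nilpotent elements of $\fg$ are still in
bijection with the unipotent elements of $G$, compatibly with $G$ and $F$.
The $\gamma_x$ are still the characters of the GGGR's, since $\psi_x$ is
given by a linear form on a sum of root spaces. No other property of $\fg$
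has been used.
\end{rem}

\end{document}
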